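\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Env}{\mathcal{N}}
\newcommand{\numin}{\nu_{\min}}
\newcommand{\brac}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\title[Duration of ringdown on Kerr]{Threshold estimates on the branch cut and the duration of ringdown on Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

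\begin{document}

\begin{abstract}
We determine the time at which the quasinormal ringdown of scalar waves on a subextremal Kerr black hole gives way to the polynomial tail, asymptotically in the azimuthal number $k$. Locally in space, waves decay at the rate $\numin/2$ of the least damped quasinormal modes up to time $(4/\numin+o(1))|k|\log|k|$, and like $t^{-2|k|-3}$ afterwards. Here $\numin$ is the smallest Lyapunov exponent of a trapped null geodesic. Exponential decay of high frequency waves was previously known on logarithmic time scales. The proof starts from Stucker's observation that the centrifugal barrier makes the complex scaled operator uniformly elliptic down to zero energy. We use this to compute the jump of the resolvent across its branch cut, which is superexponentially small in $k$, with a small relative error. This yields a version of Price's law that is uniform in $k$.
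\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how long a Kerr black hole rings. A wave on a black hole background first decays exponentially, oscillating at the complex frequencies known as quasinormal modes (QNM). It ends in an inverse polynomial tail, as predicted by Price \cite{Pri72}. For scalar waves on Kerr, each stage has a rigorous theory. The tail is described in \cite{Tat13,Hin22,AAG23,MZ23}, and QNM were constructed in \cite{Stu24,GW24}. The passage from one stage to the other is less well understood. In \cite[\S 1.1]{Stu24}, Stucker poses as open questions the time scale on which the tail overtakes the QNM and its dependence on the initial data. We answer them for data of large azimuthal number, in the full subextremal range.

Let $g$ be the Kerr metric with mass $m>0$ and $|a|<m$, and put $\Delta=r^2-2mr+a^2=(r-r_+)(r-r_-)$. In Boyer--Lindquist coordinates on the exterior $r>r_+$, the operator $\mathcal P=(r^2+a^2\cos^2\theta)\Box_g$ is
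\[
\mathcal P=\frac{\bigl((r^2+a^2)\partial_t+a\partial_\varphi\bigr)^2}{\Delta}-\partial_r\Delta\partial_r-a^2\sin^2\theta\,\partial_t^2-2a\partial_t\partial_\varphi-\Delta_{\Sph^2}.
\]
Fix $r_+<r_1<r_2$ such that $(r_1,r_2)$ contains $[\frac52m,3m]$ and the radii of all trapped null geodesics. Let $X=[r_1,r_2]\times\Sph^2$, with the measure $\sin\theta\,dr\,d\theta\,d\varphi$, and let
\[
\mathcal D_k=\{f\in C_c^\infty(X^\circ),\ \partial_\varphi f=ikf\},\qquad k\in\mathbb Z.
\]
We write $E(t)f$ for the restriction to $X$ of the forward solution of $\mathcal Pu=\delta(t)f$. Every solution with Cauchy data in $\mathcal D_k$ has the form $\partial_tE(t)f_0+E(t)f_1$ with $f_0,f_1\in\mathcal D_k$. Throughout, $d$ is any fixed, sufficiently large integer. We measure local decay by the envelope
\[
\Env_k(t)=\sup\bigl\{\|E(t')f\|_{L^2(X)},\ t'\geq t,\ f\in\mathcal D_k,\ \|f\|_{H^d}\leq1\bigr\}.
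\]
Finally, $\numin>0$ denotes the smallest rate, per unit of $t$, at which a trapped null geodesic repels its neighbors. See \eqref{nu} for a formula.

\begin{thm}\label{thm_duration}
For every $\epsilon>0$ there exist $C,k_0>0$ such that for $|k|\geq k_0$ and all $t\geq C\log|k|$,
\[
1-\epsilon\leq\frac{-\log\Env_k(t)}{\min\bigl\{\frac12\numin t,\ (2|k|+3)\log t\bigr\}}\leq1+\epsilon.
\]
\end{thm}

In this range the two entries of the minimum agree at the time
\begin{equation}\label{t_k}
t_k=\Bigl(\frac{4}{\numin}+o(1)\Bigr)|k|\log|k|.
\end{equation}
Thus the ringdown lasts until $t_k$ and no longer. For a Schwarzschild black hole, $\numin=1/(\sqrt{27}m)$ and $t_k\sim12\sqrt3\,m|k|\log|k|$.

The closest earlier result is due to Dyatlov \cite[Thm.\ 1]{Dya15}. For data localized at frequency $\lambda$, he bounds the local energy norm by $O(\lambda^{1/2}e^{-(\numin-\epsilon)t/2}+\lambda^{-N})$ for $t\leq T\log\lambda$, with $T,N$ arbitrary but fixed. His theorem also covers perturbations of the metric and loses fewer derivatives than ours, but its remainder hides the decay beyond logarithmic times. The rigorous forms of Price's law either fix the angular mode, with constants that depend on it \cite{DSS11,Hin22}, or sum over all modes at the rate $t^{-3}$ \cite{DSS12}. In the physics literature, the tail of a fixed mode was computed from the branch cut of the Green's function by Leaver \cite{Lea86}, see \cite{CKO16} for Kerr, and its competition with the QNM is studied numerically, for instance in \cite{GO26}.

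One can guess \eqref{t_k} by equating the fixed-mode tail with $e^{-\numin t/2}$. The difficulty is that fixed-mode asymptotics hold as $t\to\infty$ and give no information at a prescribed $k$-dependent time. The next theorem removes this difficulty. Let $Y_k$ be the normalized spherical harmonic of degree $|k|$ and azimuthal number $k$. Let $Z_k(r)Y_k$ be the stationary solution that is regular at the future horizon and satisfies $Z_k\sim r^{|k|}$ at infinity, see \eqref{Z}. Define the rank one operators
\[
\mathcal Z_kf=\brac{f,\overline{Z_k}Y_k}\,Z_kY_k,\qquad T_k(t)=(-1)^{k+1}\frac{4m\,(2|k|+2)!}{\bigl((2|k|+1)!!\bigr)^2}\,\frac{\mathcal Z_k}{t^{2|k|+3}}.
\]
Unmarked operator norms are taken on $L^2$.

\begin{thm}\label{thm_price}
Let $0<\gamma<\numin/2$. There exist $C,k_0>0$ such that for $|k|\geq k_0$, $f\in\mathcal D_k$ and $t>0$,
\[
\|E(t)f-T_k(t)f\|_{L^2(X)}\leq C\Bigl(\frac{|k|}{t}+|k|^{-1/3}\Bigr)\|T_k(t)\|\,\|f\|_{L^2}+Ce^{-\gamma t}\|f\|_{H^d}.
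\]
Moreover, $\|T_k(t)\|\asymp|k|^{-1/2}\rho^{2|k|}t^{-2|k|-3}$ for a constant $\rho=\rho(m,a,r_2)>0$.
\end{thm}

\begin{rmk}
For $t\gg|k|$ the tail therefore depends on the data, to leading order, only through the number $\brac{f,\overline{Z_k}Y_k}$. If $a=0$, rotation invariance turns Thm.\ \ref{thm_price} into a statement about every spherical harmonic of large degree $\ell$, with $\ell$ in place of $|k|$. The coefficient of $T_k$ is then the classical one. Our results are asymptotic in $k$ and give no numerical value for the transition time of a low mode.
\end{rmk}

Both theorems come from a description of the cutoff resolvent
\[
\Res_k(\sigma)f=\int_0^\infty e^{i\sigma t}E(t)f\,dt,\qquad f\in\mathcal D_k,\quad\Im\sigma\gg0.
\]
By \cite{Stu24}, it continues meromorphically to $\C\setminus i\R_{\leq0}$, and its poles are QNM.

\begin{thm}\label{thm_resolvent}
Let $0<\gamma<\numin/2$ and let $|k|$ be large. Then $\Res_k$ is holomorphic in $\{\Im\sigma\geq-\gamma\}\setminus i[-\gamma,0]$. Uniformly in $k$ and $0<\tau\leq\gamma$, its jump across the cut is
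\begin{equation}\label{jump}
\Res_k(-i\tau+0)-\Res_k(-i\tau-0)=\frac{(-1)^{k+1}8\pi im\,\tau^{2|k|+2}}{\bigl((2|k|+1)!!\bigr)^2}\Bigl(\mathcal Z_k+O\bigl(\tau+|k|^{-1/3}\bigr)\|\mathcal Z_k\|\Bigr).
\end{equation}
If instead $\gamma>\numin/2$, then $\Res_k$ has a pole in $\Im\sigma>-\gamma$ for all large $|k|$.
\end{thm}

A high energy gap of unspecified width appears in \cite[Thm.\ 1.4]{Stu24}. The relation between QNM and trapped geodesics was proved for spherically symmetric black holes in \cite{SBZ97} and for slowly rotating Kerr--de Sitter in \cite{Dya12}. For Kerr it was derived formally in \cite{YNZ12}.

The idea behind \eqref{jump} is taken from Stucker's work on resonance counting for Schwarzschild \cite{Stu26}. At large angular momentum $\ell$, the radial operator behaves at infinity like a Schr\"odinger operator with a repulsive inverse-square potential. After complex scaling it is elliptic uniformly down to zero energy, with effective semiclassical parameter $(\ell+|\sigma|r)^{-1}$. In \cite{Stu26} this is used to exclude resonances near the real axis. Since we separate variables, we can implement it by WKB estimates instead of a pseudodifferential calculus; for real energies, compare \cite{CSST08}. We then rotate the contour through the angles $\pm\pi$, which reaches the two sides of the cut. The two rotated contours lie over the same half-line $r\ll0$. The jump thus becomes the monodromy of a single elliptic solution around the black hole, and it can be computed with a small relative error.

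Our proofs use classical ODE asymptotics from \cite{Olv74} and the basic properties of semiclassical defect measures. They do not rely on mode stability or on earlier resolvent estimates.

\subsection{Outline of the paper}
\begin{itemize}
\item In \S\ref{sec_prelim}, we separate variables, describe the trapped geodesics and state a WKB lemma.
\item In \S\ref{sec_radial}, we bound the radial Green's function uniformly in all parameters. The threshold ellipticity enters in \S\ref{sec_infinity}.
\item In \S\ref{sec_strip}, we combine this bound with an averaging argument on the sphere and continue $\Res_k$ to a slit strip.
\item In \S\ref{sec_cut}, we prove the jump formula \eqref{jump}.
\item In \S\ref{sec_time}, we return to the time domain. We prove Thm.\ \ref{thm_price}, construct weakly damped QNM, and deduce Thm.\ \ref{thm_duration}.
\end{itemize}

\section{Separation of variables and trapped geodesics}\label{sec_prelim}

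\subsection{The radial equation}
Put $b=\sqrt{m^2-a^2}$ and $x=r-m$, so that $\Delta=x^2-b^2$. On functions of azimuthal number $k$, the spectral family $P(\sigma)=e^{i\sigma t}\mathcal Pe^{-i\sigma t}$ equals $-\partial_r\Delta\partial_r-K^2/\Delta+\A(\sigma)$, where
\[
K=(r^2+a^2)\sigma-ak,\qquad\A(\sigma)=-\Delta_{\Sph^2}-2ak\sigma+a^2\sigma^2\sin^2\theta.
\]
Replace $\A$ by a parameter $\lambda\in\C$ and use the variable $s=\frac1{2b}\log\frac{r-r_+}{r-r_-}$, for which $\partial_s=\Delta\partial_r$. The radial equation becomes
\begin{equation}\label{radial}
R_{ss}=qR,\qquad q=\lambda\Delta-K^2.
\end{equation}
We write $y=R_s/R$ for logarithmic derivatives and $W(R,\tilde R)=R\tilde R_s-\tilde RR_s$.

Let $K_+=K(r_+)$. The horizon solution $R_H$ is $e^{-iK_+s}$ times a function holomorphic near $r_+$, whose value at $r_+$ is $1/\Gamma(1-iK_+/b)$. It is entire in $(\sigma,\lambda)$. It vanishes identically only if $iK_+/b\in\N$ and the Frobenius series contain no logarithm. In that case the monodromy around $r_+$ is the scalar $e^{\pi K_+/b}$.

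For $\arg\sigma\in[-\frac\pi2,\frac{3\pi}2]$, the outgoing solution is determined by
\begin{equation}\label{outgoing}
R_\infty\sim e^{i\sigma x}x^{2im\sigma-1},\qquad x\to\infty,\quad|\arg\sigma+\arg x-\tfrac\pi2|<\tfrac{3\pi}2,
\end{equation}
see \cite[Ch.\ 7]{Olv74}. It is holomorphic in $(\sigma,\lambda)$ and recessive along the ray $-i\sigma x>0$. For $\sigma=0$ and $\lambda=\ell(\ell+1)$, we let $R_\infty$ be the solution asymptotic to $x^{-\ell-1}$. The radial Green's function, with respect to $dr$, is
\[
G(\sigma,\lambda;r,r')=\frac{R_H(\min(r,r'))\,R_\infty(\max(r,r'))}{W(R_\infty,R_H)}.
\]
Complex conjugation corresponds to $(\sigma,k,\lambda)\to(-\bar\sigma,-k,\bar\lambda)$.

\subsection{Trapped null geodesics}
The facts in this subsection are standard, compare \cite[\S 3]{Dya15}. Call a real triple $(\omega,k,\lambda)$ admissible if
\[
\lambda\geq\lambda_-(\omega,k):=\inf_\theta\,(a\omega\sin\theta-k/\sin\theta)^2.
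\]
The function $\lambda_-$ is continuous and homogeneous of degree two. Put $U=K^2-\lambda\Delta$ with $\sigma=\omega$.

First take $\omega=1$ and $k=\xi$. Then
\[
\partial_r\frac{K}{\sqrt\Delta}=\frac{x}{\Delta^{3/2}}\Bigl(\frac{2r\Delta}{x}-K\Bigr).
\]
The bracket equals $-K_+$ at $r_+$ and has derivative $2x+2mb^2/x^2>0$. If $K_+\leq0$, then $K/\sqrt\Delta$ increases strictly from $-\infty$ or $0$ to $\infty$. If $K_+>0$, then $K^2/\Delta$ has exactly one critical point $r_0(\xi)$, a non-degenerate minimum, whose value we call $\lambda_*(\xi)$. Let $\Xi$ be the set of $\xi$ with $K_+>0$ for which $(1,\xi,\lambda_*(\xi))$ is admissible.

\begin{lemma}\label{lem_cases}
Let $(\omega,k,\lambda)\neq0$ be admissible. Then $\lambda>0$ if $\omega=0$ or $K_+=0$, and one of the following holds.
\begin{enumerate}
\item[(i)] $U>0$ on $[r_+,\infty)$, and $K$ has the sign of $\omega\neq0$ there.
\item[(ii)] The zeros of $U$ are simple in $[r_+,\infty)$, and $\{r>r_+,\ U<0\}$ is a non-empty interval.
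\item[(iii)] $\omega\neq0$, $\xi=k/\omega\in\Xi$ and $\lambda=\omega^2\lambda_*(\xi)$. The only zero of $U$ in $[r_+,\infty)$ is a double zero at $r_0(\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\omega=0$, then $\lambda\geq k^2$, hence $\lambda>0$, and (ii) holds. Otherwise we may take $\omega=1$. If $\lambda=0$, then $\xi=a\sin^2\theta$ for some $\theta$, so $K_+>0$. Thus $K_+\leq0$ implies $\lambda>0$ and (ii). If $K_+>0$, we obtain (i), (ii) or (iii) according as $\lambda<\lambda_*$, $\lambda>\lambda_*$ or $\lambda=\lambda_*$.
\end{proof}

For $\omega=1$ and $\lambda=\lambda_*(\xi)$, put $Q=\lambda_*-(\xi-a)^2$ and $B=Q+\xi^2-a^2$. Then
\begin{align*}
U&=r^4-Br^2+2m\lambda_*r-a^2Q,\\
V&:=\lambda_*\sin^2\theta-(a\sin^2\theta-\xi)^2=Q-B\cos^2\theta-a^2\cos^4\theta.
\end{align*}
The equation $U'(r_0)=0$ gives $B=2r_0^2+m\lambda_*/r_0>0$. Hence $\Xi=\{Q\geq0\}$. The function $\sqrt{\lambda_*}-|\xi-a|$ is concave, since $\sqrt{\lambda_*}$ is a minimum of affine functions. It is positive at $\xi=a$ and negative near both ends of its domain. So $\Xi$ is a compact interval, and $Q>0$ in its interior.

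In a suitable parameter, null geodesics satisfy
\[
\dot r^2=U,\qquad\bigl((\cos\theta)^{\cdot}\bigr)^2=V,\qquad\dot t=\frac{(r^2+a^2)K}{\Delta}+a(\xi-a\sin^2\theta).
\]
The trapped ones have $r=r_0(\xi)$ with $\xi\in\Xi$. Along them $\dot t>0$, because $|\xi-a\sin^2\theta|\leq\sqrt{\lambda_*}=K/\sqrt\Delta$. Since $B>0$, the function $\cos\theta$ is periodic, and averages $\brac{\cdot}$ over a period are continuous in $\xi\in\Xi$. We define
\begin{equation}\label{nu}
\varkappa(\xi)=\sqrt{\tfrac12U''(r_0)},\qquad\nu(\xi)=\frac{\varkappa(\xi)}{\brac{\dot t}},\qquad\numin=\min_{\Xi}\nu.
\end{equation}
Thus $\nu(\xi)$ is the expansion rate of $r-r_0$ per unit of $t$. For $a=0$ we have $r_0=3m$, $\varkappa=\sqrt{27}m$ and $\dot t=27m^2$.

\subsection{WKB solutions on complex contours}
Consider an equation $u''=\Phi u$ with $\Phi$ holomorphic and non-zero near an oriented path in the $v$-plane. The path is called progressive for a branch $p=\sqrt\Phi$ if $\Re(p\,dv)\geq0$ along it. Put
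\[
\mathcal V=\sup\frac{|\Phi'|}{|\Phi|^{3/2}}+\int\Bigl(\frac{|\Phi''|}{|\Phi|^{3/2}}+\frac{|\Phi'|^2}{|\Phi|^{5/2}}\Bigr)|dv|.
\]
The following is the Liouville--Green theorem \cite[Ch.\ 6, \S 11]{Olv74}.

\begin{lemma}\label{lem_wkb}
Suppose that the path is progressive and that $\mathcal V$ is small. Assume either that $u'=pu$ at the initial point, or that the path starts at a singular point where $\Re\int p\,dv$ diverges and $u$ is recessive. Then along the path
\[
u=\mathrm{const}\cdot p^{-1/2}e^{\int p\,dv}\bigl(1+O(\mathcal V)\bigr),\qquad u'/u=p\,\bigl(1+O(\mathcal V)\bigr).
\]
In the second case the errors tend to zero at the initial point.
\end{lemma}

\section{Semiclassical estimates for the radial equation}\label{sec_radial}

Fix $\eta_0,C_1>0$. We consider $\sigma=\omega+i\eta$ with $|\eta|\leq\eta_0$ and $\arg\sigma\in[-\frac\pi2,\frac{3\pi}2]$, so that both sides of the cut are included. We let $\lambda$ range over
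\[
\mathcal S=\bigl\{\Re\lambda\geq\lambda_-(\omega,k)-C_1(|\omega|+|k|),\ |\Im\lambda|\leq C_1(|\omega|+|k|)\bigr\}.
\]
We also allow $\sigma=0$ and $\lambda=\ell(\ell+1)$ with $\ell\geq|k|$. Put $h=(\omega^2+k^2+|\lambda|)^{-1/2}$ and $|R|_r=|R(r)|+|R_s(r)|$.

Let $\Xi'$ be a compact neighborhood of $\Xi$ on which $r_0$ is defined and lies in $(r_1,r_2)$. If $\xi=k/\omega\in\Xi'$, we write $\Delta_0=\Delta(r_0(\xi))$ and
\begin{equation}\label{energy}
\E=\frac1{\omega\varkappa(\xi)}\Bigl(\frac{K(r_0(\xi))^2}{\Delta_0}-\lambda\Bigr).
\end{equation}
This measures the distance from the barrier top. Note that $\Im\E$ is bounded.

\begin{prop}\label{prop_radial}
There exists $N$ such that for every $\epsilon>0$ the following holds for some $C,k_0$. Let $|k|\geq k_0$, and suppose that $k/\omega\notin\Xi'$ or that $|\E+i(2j+1)|\geq\epsilon$ for all $j\in\N_0$. Then $W(R_\infty,R_H)\neq0$ and
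\begin{equation}\label{kernel}
|R_H|_r\,|R_\infty|_{r'}\leq Ch^{-N}|W(R_\infty,R_H)|,\qquad r_1\leq r\leq r'\leq r_2.
\end{equation}
\end{prop}

It suffices to show that every sequence of such parameters with $|k|\to\infty$ has a subsequence along which \eqref{kernel} holds, with $N$ independent of the sequence and of $\epsilon$. By conjugation we may assume $\omega\geq0$. We may also assume that $(h\omega,hk,h^2\lambda)$ tends to a triple $(\hat\omega,\hat k,\hat\lambda)$, which is real, non-zero and admissible. Denote the corresponding functions by $\hat K$ and $U$. Then $h^2q\to-U$ locally uniformly, and $\Im(h^2q)=O(h)$ for bounded real $r$. We choose the branch of $\sqrt q$ so that
\[
h\sqrt q\to\sqrt{-U}\quad\text{where }U<0,\qquad h\sqrt q\to-i\sgn(\hat K)\sqrt U\quad\text{where }U>0.
\]

\subsection{Estimates near infinity}\label{sec_infinity}
Substituting $R=x^{1/2}\Delta^{-1/2}u$ and $v=\log x$ in \eqref{radial} gives
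\begin{equation}\label{Phi}
u_{vv}=\Phi u,\qquad\Phi=\frac14+\frac{x^2(q-b^2)}{\Delta^2}.
\end{equation}

\begin{lemma}\label{lem_infinity}
If $x_1$ is large enough, then $y_\infty=-\sqrt q+O(1)$ for $x\in[x_1,2x_1]$.
\end{lemma}
\begin{proof}
For large complex $x$ we have
\[
\Phi=\lambda+2ak\sigma+\tfrac14-\sigma^2x^2+O\bigl(|\sigma|^2|x|+h^{-2}|x|^{-1}\bigr),
\]
and the $v$-derivatives of the remainder obey the same bound.

Consider first the threshold case $\hat\omega=0$, in which $h\sigma\to0$ and $\hat\lambda>0$. On the ray $-i\sigma x>0$ (the positive axis if $\sigma=0$), and also in the annulus $x_1\leq|x|\leq4x_1$, we find
\begin{equation}\label{threshold}
\begin{gathered}
\Phi=\bigl(\hat\lambda h^{-2}+|\sigma x|^2\bigr)\bigl(1+O(x_1^{-1})+o(1)\bigr),\\
|\Phi_v|+|\Phi_{vv}|\leq C\bigl(|\sigma x|^2+h^{-2}|x|^{-1}\bigr).
\end{gathered}
\end{equation}
This is the threshold ellipticity of \cite{Stu26}. Follow the ray from infinity to $|x|=4x_1$, and then a straight segment in the $v$-plane to the given real point. Along this path $\Re dv\leq-c|dv|$ with an absolute constant $c>0$, so it is progressive for $-\sqrt\Phi$. Moreover
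\[
\int\frac{|\sigma x|^2+h^{-2}|x|^{-1}}{(h^{-1}+|\sigma x|)^3}\,|dv|=O(h)
\]
uniformly as $\sigma\to0$, so $\mathcal V=O(h)$. The claim follows from Lemma \ref{lem_wkb}.

If $\hat\omega>0$, then $\Phi=-\sigma^2x^2(1+O(x_1^{-1}))$ for $|x|\geq x_1$. The vertical half-line descending from $x+i\infty$ to $x$ is progressive for $p\approx i\sigma x$, and again $\mathcal V=O(h)$.
\end{proof}

\subsection{Estimates near the event horizon}

\begin{lemma}\label{lem_horizon}
If $\delta>0$ is small enough, then along the sequence eventually $R_H\not\equiv0$, and $y_H=\sqrt q+O(1)$ for $r-r_+\in[\delta^2/4,\delta^2]$.
\end{lemma}
\begin{proof}
Suppose first that $\pm\hat K(r_+)>0$. Then $q=-K_+^2(1+O(r-r_+))$. A half-line in the $s$-plane that comes from $\Re s=-\infty$ with direction $e^{\pm i\pi/4}$ is progressive for $p\approx-iK_+$, and $R_H$ is recessive on it. Since $r-r_+=O(e^{2b\Re s})$, we have $\mathcal V=O(h)$, and Lemma \ref{lem_wkb} applies.

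Now suppose that $\hat K(r_+)=0$, so that $\hat\lambda>0$. Put $\zeta=\sqrt{r-r_+}$ and fix $0<\delta_0\ll\delta$. For $\delta_0/2\leq|\zeta|\leq\delta$ we have
\[
\sqrt q\,ds=h^{-1}\bigl(c_0+O(\zeta^2)+o(1)\bigr)d\zeta,\qquad c_0>0.
\]
Let $R_d$ be a solution with $y=-\sqrt q$ at $\zeta=\delta$, and $R_g$ one with $y=\sqrt q$ at $\zeta=\delta_0$. Normalize both to equal $1$ at $\delta_0$. The polygon $\delta\to\delta_0\to i\delta_0\to-\delta_0$ is progressive for $-\sqrt q$. Lemma \ref{lem_wkb} and Gronwall's inequality give, for small $h$,
\[
|R_d(-\delta_0)|\geq e^{c\delta_0/h},\qquad|R_g(-\delta_0)|\leq e^{C\delta_0/h},
\]
with $c,C$ independent of $\delta_0$.

Let $R=\alpha R_g+\beta R_d$ be a non-zero solution that is multiplied by $e^{\pi K_+/b}$ when $r$ encircles $r_+$, that is, when $\zeta$ moves from $\delta_0$ to $-\delta_0$. This factor has modulus $e^{o(1/h)}$. Hence $|\beta|\leq e^{C\delta_0/h}|\alpha|$. In particular $R_d$ is not such a solution, so the monodromy is not that scalar and $R_H\not\equiv0$. We may therefore take $R=R_H$. On $[\delta/2,\delta]$ we have $|R_d/R_g|\leq e^{-c(\delta/2-\delta_0)/h}$. If $\delta_0/\delta$ is small, $\beta R_d$ is exponentially smaller than $\alpha R_g$ there, and the claim follows.
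\end{proof}

\subsection{Non-trapping energies}
The next lemma is a one-dimensional form of Burq's argument \cite{Bur02}.

\begin{lemma}\label{lem_nontrapping}
Let $I'\subset I^\circ$, with $I,I'$ compact intervals. As $h\to0$, let $Q_h\to Q_0$ and $\Im Q_h=O(h)$ in $C^\infty(I)$. Assume that the zeros of $Q_0$ are simple and lie in the interior of $I'$, and that $\{Q_0>0\}$ is an interval or empty. Let $u_\mp$ solve $h^2u''=Q_hu$, with
\[
hu_\mp'/u_\mp=\pm\sqrt{Q_h}+O(h)
\]
on the left, respectively right, component of $I\setminus I'$. Here the root has positive real part where $Q_0>0$, and it is one continuous branch if $Q_0<0$ on all of $I$. Then for small $h$ and an absolute constant $N_0$,
\[
\bigl(|u_-|+|u_-'|\bigr)(s)\,\bigl(|u_+|+|u_+'|\bigr)(s')\leq Ch^{-N_0}|W(u_+,u_-)|
\]
for $s\leq s'$ in any fixed compact subset of the interior of $I'$.
\end{lemma}
\begin{proof}
We claim that $W(u_+,u_-)\neq0$ and that the associated Green's operator of $-h^2\partial^2+Q_h$ has norm $O(h^{-1})$ on $L^2(I')$. Otherwise, along a subsequence, there are functions $u$ that are proportional to $u_\mp$ outside $I'$ and satisfy
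\[
\|u\|_{L^2(I)}=1,\qquad\|(-h^2\partial^2+Q_h)u\|_{L^2(I)}=o(h).
\]
Let $\mu$ be a semiclassical defect measure of $u$ on $T^*I^\circ$. It is supported on the zero set of the symbol $\varsigma^2+Q_0$, and its support is invariant under the Hamiltonian flow \cite[\S E.3]{DZ19}.

On a component of $I\setminus I'$ where $Q_0>0$, the function $|u|$ decays exponentially towards $\partial I$. On one where $Q_0<0$, its values are mutually comparable, because $\Re\sqrt{Q_h}=O(h)$. So no mass escapes to $\partial I$, and $\mu\neq0$. Over a component of the second kind, the first order equation for $u$ shows that $\mu$ vanishes on one of the two branches $\varsigma=\pm\sqrt{-Q_0}$. By our assumptions, every component of the characteristic curve contains such a branch. Hence $\mu=0$, a contradiction.

Now restrict the Green's operator to $[s-h^2,s]\times[s',s'+h^2]$, where it has rank one. On an interval of length $h^2$, the Cauchy data of a solution are bounded by a fixed power of $h^{-1}$ times its $L^2$ norm. This gives the pointwise bound.
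\end{proof}

In cases (i) and (ii) of Lemma \ref{lem_cases}, we apply Lemma \ref{lem_nontrapping} with $Q_h=h^2q$. The components of $I\setminus I'$ are the intervals of Lemmas \ref{lem_infinity} and \ref{lem_horizon}. This proves \eqref{kernel} in these two cases.

\subsection{The barrier top}\label{sec_top}
It remains to treat case (iii). Here $\omega\asymp h^{-1}$, and we redefine $h=1/\omega$. Let $\xi=k/\omega$, let $U_\xi$ be the potential of the triple $(1,\xi,\lambda_*(\xi))$, and let $s_0=s(r_0(\xi))$. By \eqref{energy},
\begin{equation}\label{top}
-h^2q=U_\xi+h\varkappa\E\Delta+h\,e(r),\qquad U_\xi=\varkappa^2\Delta_0^2(s-s_0)^2+O\bigl((s-s_0)^3\bigr),
\end{equation}
where $e$ is a quartic polynomial with bounded coefficients that vanishes at $r_0$. Put $\delta=\sqrt{h(1+|\E|)}$, and note that $\delta\to0$.

\smallskip\noindent\emph{The outer regions.}
Let $\zeta=\int_{s_0}^s\sqrt{U_\xi}\,ds$, where the root has the sign of $s-s_0$. This maps each of $(r_+,r_0)$ and $(r_0,\infty)$ analytically onto $(0,\infty)$. It behaves like $\frac12\varkappa\Delta_0(s-s_0)^2$ at $r_0$, like $x+2m\log x$ at infinity, and like a negative multiple of $s$ at the horizon. Hence both inverse maps extend holomorphically to a fixed sector $|\arg\zeta|\leq\beta$.

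If $M$ is large, then by \eqref{top} the ratio $-h^2q/U_\xi$ is close to $1$ for $|\zeta|\geq M\delta^2$ in this sector. Let $0\leq\arg\zeta\leq\beta$ and $|\zeta|\geq M\delta^2$. The ray from $\zeta+e^{i\beta}\infty$ to $\zeta$ is progressive for $p\,ds\approx ih^{-1}d\zeta$, and $\mathcal V=O(h+h/|\zeta|)$. The recessive solution on it is $R_\infty$ on the right of $r_0$, and $R_H$ on the left. On their respective sides, both therefore satisfy
\begin{equation}\label{outer}
y=i\sqrt{-q}\,\bigl(1+O(h+h/|\zeta|)\bigr),\qquad\sqrt{-q}\approx h^{-1}\sqrt{U_\xi}.
\end{equation}

\smallskip\noindent\emph{The inner region.}
Suppose first that $|\E|\to\infty$. Put $s=s_0+\delta w$ and $\tilde h=h/\delta^2\to0$. Then \eqref{radial} reads $\tilde h^2R_{ww}=Q_{\tilde h}R$ with $Q_{\tilde h}=h^2q/\delta^2$. Along a subsequence,
\[
Q_{\tilde h}\to-\varkappa^2\Delta_0^2w^2\mp\varkappa\Delta_0,\qquad\Im Q_{\tilde h}=O(\tilde h).
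\]
By \eqref{outer}, Lemma \ref{lem_nontrapping} applies on large fixed $w$-intervals. Since $\tilde h,\delta\geq h$, we obtain \eqref{kernel} for $r,r'$ in an inner region $|s-s_0|\leq M'\delta$, with an absolute exponent.

Suppose next that $\E$ converges, and put $w=\sqrt{\omega\varkappa\Delta_0}\,(s-s_0)$. Locally uniformly in $w\in\C$, the equation converges to Weber's equation $-u_{ww}=(w^2+\E)u$. Normalize $R_\infty$ and $R_H$ to equal $1$ at $w=M'$ and $w=-M'$, with $M'$ large. By \eqref{outer}, any limits of these functions satisfy $u_w/u\sim iw$ as $w\to\pm e^{i\beta/4}\infty$, respectively. They are thus the parabolic cylinder functions recessive in these directions. Their Wronskian is a non-zero multiple of $1/\Gamma(\frac{1-i\E}2)$, which has simple zeros exactly at $\E=-i(2j+1)$. Away from these points we obtain \eqref{kernel} in the inner region, together with the locally uniform limit
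\begin{equation}\label{weber}
\sqrt{\omega\varkappa\Delta_0}\;G\longrightarrow G_{\mathrm W}(\E;w,w').
\end{equation}
Here $G_{\mathrm W}$ is the outgoing Green's function of Weber's equation. Its residue at $\E=-i$ is a non-zero multiple of $e^{i(w^2+w'^2)/2}$.

\begin{proof}[Proof of Proposition \ref{prop_radial}]
Only the extension of \eqref{kernel} beyond the inner region is left. For $r\in[r_1,r_2]$ outside that region, \eqref{top} gives
\[
-\Re q\asymp h^{-2}(s-s_0)^2,\qquad|q_s|\leq Ch^{-2}|s-s_0|,\qquad|\Im q|\leq Ch^{-1}.
\]
So for every solution, $\mathcal F=|R_s|^2-(\Re q)|R|^2$ satisfies $|\mathcal F_s|\leq C\mathcal F/|s-s_0|$. The constant depends only on $m,a,r_1,r_2,\eta_0,C_1$. Hence $|R|_r$ is at most $h^{-C}$ times its value at the nearest point of the inner region. Passing to nearest points preserves the inequality $r\leq r'$, and \eqref{kernel} follows.
\end{proof}

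\section{The resolvent in a slit strip}\label{sec_strip}

By the standard exponential energy bound and finite speed of propagation, there is an $\eta_1$, independent of $k$, with the following property. For $\Im\sigma>\eta_1$, the Laplace transform of the forward solution converges and is a bounded function of $r\in(r_+,\infty)$ with values in $L^2(\Sph^2)$. Fix $\eta_0>1+\eta_1+\numin$.

On azimuthal number $k$, the operator $\A(\omega)$ is self-adjoint and bounded below by $\lambda_-(\omega,k)$, and $\|\A(\sigma)-\A(\omega)\|\leq C(|\omega|+|k|)$. We can therefore fix $C_1$ so that $\|(\lambda-\A(\sigma))^{-1}\|\leq1$ outside the interior of $\mathcal S$. Near the barrier top we need to locate the spectrum more precisely.

\begin{lemma}\label{lem_angular}
Consider a sequence with $|k|\to\infty$, $k/\omega\to\xi\in\Xi'$, $\eta\to\eta_\infty$ and $\E\to\E_\infty$. Suppose that there are unit vectors $u\in L^2(\Sph^2)$ of azimuthal number $k$ with $\|(\A(\sigma)-\lambda)u\|=o(|\omega|)$. Then $\xi\in\Xi$ and $\Im\E_\infty=2\eta_\infty/\nu(\xi)$.
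\end{lemma}
\begin{proof}
Assume $\omega>0$ and put $h=1/\omega$. Along a subsequence,
\[
h^2(\A(\sigma)-\lambda)=h^2(\A(\omega)-\Re\lambda)+ih\mathsf b+o(h),\qquad\mathsf b=2a\eta_\infty(a\sin^2\theta-\xi)-\lim\frac{\Im\lambda}{\omega}.
\]
Let $\mathsf p$ be the semiclassical principal symbol of $h^2\A(\omega)$. A defect measure $\mu$ of $u$ is a probability measure on the subset of $T^*\Sph^2$ where $\mathsf p=\lambda_*(\xi)$ and the angular momentum about the axis is $\xi$. This set is non-empty only if $\xi\in\Xi$. By \cite[\S E.3]{DZ19}, we have $\int(H_{\mathsf p}\phi+2\mathsf b\phi)\,d\mu=0$ for all smooth $\phi$. Consequently
\[
\int\exp\Bigl(2\int_0^T\mathsf b\circ e^{tH_{\mathsf p}}\,dt\Bigr)d\mu=1\qquad\text{for all }T\in\R.
\]
On the support of $\mu$, the function $\cos\theta$ performs the periodic motion of \S\ref{sec_prelim}, at twice the speed. Letting $T\to\infty$ shows that $\brac{\mathsf b}=0$. Inserting this in \eqref{energy} gives $\varkappa\Im\E_\infty=2\eta_\infty\brac{\dot t}$.
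\end{proof}

\begin{prop}\label{prop_strip}
Let $0<\gamma<\numin/2$ and let $|k|$ be large. Then $\Res_k$ continues holomorphically to $\{-\gamma\leq\Im\sigma\leq\eta_0\}\setminus i[-\gamma,0]$, has boundary values on both sides of the cut, and satisfies
\[
\|\Res_k(\sigma)f\|_{L^2(X)}\leq C\brac\sigma^{-2}\|f\|_{H^d},\qquad f\in\mathcal D_k,
\]
with $C$ independent of $k$ and $d$ independent of $k,\gamma$. If $\A(\sigma)S=\lambda S$, then $\Res_k(\sigma)(\phi S)=(G(\sigma,\lambda)\phi)S$ for $\phi\in C_c^\infty((r_1,r_2))$.
\end{prop}
\begin{proof}
Since $\A(\sigma)$ is not normal, we separate variables by a contour integral, as in \cite{Dya11}. Choose $\epsilon>0$ with $2\gamma/\numin<1-3\epsilon$. If $k/\omega\in\Xi'$, consider the discs $|\E+i(2j+1)|\leq2\epsilon$ in the $\lambda$-plane that meet $\mathcal S$. Their number is bounded. By Lemma \ref{lem_angular} and the Fredholm alternative, $(\lambda-\A(\sigma))^{-1}$ exists and is uniformly bounded on them for $\eta\geq-\gamma$ and large $|k|$.

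Remove the concentric discs of half the radius from $\mathcal S$, and let $\mathcal C$ be the boundary of what remains. If $k/\omega\notin\Xi'$, let $\mathcal C=\partial\mathcal S$. Then $\mathcal C$ encloses the spectrum of $\A$, and the resolvent of $\A$ is bounded on $\mathcal C$. By Proposition \ref{prop_radial}, applied with $2C_1$ and $\epsilon/2$, the function $G$ is holomorphic and polynomially bounded near the enclosed region. With $\lambda_1=-2C_1(|\omega|+|k|)$ and $J>N+2$, consider
\begin{equation}\label{calculus}
\frac1{2\pi i}\int_{\mathcal C}(\lambda-\lambda_1)^{-J}\,G(\sigma,\lambda)\otimes(\lambda-\A)^{-1}(\A-\lambda_1)^Jf\,d\lambda.
\end{equation}
This is the holomorphic functional calculus of $\A$ applied to $G$. It does not depend on $\lambda_1$ or on the choice of contour. Both can be kept locally fixed as $\sigma$ varies, so \eqref{calculus} is holomorphic in $\sigma$. It acts as stated on eigenfunctions of $\A$. As powers of $|k|$ are absorbed by derivatives of $f$, it is bounded by $C\brac\sigma^{N'}\|f\|_{H^{N'}}$, where $N'$ depends only on $N$.

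For $\sigma\in i(\eta_1,\eta_0)$, the operator $\A(\sigma)$ is self-adjoint up to an additive constant. The coefficients of the Laplace transform in its eigenbasis solve the inhomogeneous radial equation and are bounded at both ends. They are therefore given by $G$. So \eqref{calculus} equals $\Res_k(\sigma)f$ on this segment and provides the continuation.

Finally, write $P(\sigma)=-c_2\sigma^2+\sigma P_1+P_0$ with $c_2>0$ on $X$. The identity $\Res_k(\sigma)P(\sigma)=\mathrm{Id}$ on $\mathcal D_k$ persists under continuation, and it gives
\[
\Res_k(\sigma)f=-\sigma^{-2}c_2^{-1}f+\sigma^{-2}\Res_k(\sigma)(\sigma P_1+P_0)c_2^{-1}f.
\]
Iterating this $N'+2$ times for $|\sigma|\geq1$ yields the stated decay.
\end{proof}

\section{The jump across the branch cut}\label{sec_cut}

Let $\sigma=-i\tau$ with $0<\tau\leq\gamma$. Then $\A(\sigma)-2iak\tau=-\Delta_{\Sph^2}-a^2\tau^2\sin^2\theta$ is self-adjoint. The eigenvalues of $\A(\sigma)$ are
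\[
\lambda_\ell=2iak\tau+\ell(\ell+1)+O(\tau^2),\qquad\ell\geq|k|,
\]
with orthogonal rank one projections $\Pi_\ell(\tau)$. Denote by $R_\pm$ and $G_\pm$ the boundary values of $R_\infty$ and $G$ at $-i\tau\pm0$, with $\lambda=\lambda_\ell$. By Proposition \ref{prop_strip},
\begin{equation}\label{blocks}
\Res_k(-i\tau+0)-\Res_k(-i\tau-0)=\sum_{\ell\geq|k|}(G_+-G_-)\otimes\Pi_\ell(\tau).
\end{equation}
We fix $\ell\geq|k|$ and put $L=\ell+\frac12$. In this section $|k|$ is large and all estimates are uniform in $k,\ell,\tau$.

A subscript $0$ on $q$ or $\Phi$ refers to $\tau=0$. Thus $q_0=\ell(\ell+1)\Delta-a^2k^2$ is even in $x$, and
\begin{equation}\label{q_diff}
q-q_0=\tau^2(r^2+a^2)^2-4iakm\tau r+O(\tau^2)\Delta.
\end{equation}
At $\tau=0$, equation \eqref{radial} is the associated Legendre equation. Its horizon solution is a multiple of
\begin{equation}\label{Z}
Z=Z_{\ell k}=\frac{(2b)^\ell}{\binom{2\ell}{\ell}}\Bigl(\frac{r-r_+}{r-r_-}\Bigr)^{iak/2b}P_\ell^{(iak/b,\,-iak/b)}\Bigl(\frac xb\Bigr)\sim x^\ell,
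\end{equation}
where $P_\ell^{(\cdot,\cdot)}$ is the Jacobi polynomial. In the introduction, $Z_k=Z_{|k|,k}$. Let $D\sim x^{-\ell-1}$ be the decaying solution. It is single-valued in $|x|>b$, and
\[
D(-x)=(-1)^{\ell+1}D(x),\qquad W(D,Z)=2L.
\]

\subsection{Solutions recessive at infinity}
For $\tau>0$, define solutions of \eqref{radial} on the half-lines $\pm x>b$ by
\[
F_\pm\sim e^{-\tau|x|}|x|^{\mp2m\tau-1},\qquad x\to\pm\infty.
\]
By \eqref{outgoing}, $R_+$ is the continuation of $-e^{2\pi im\tau}F_-$ through the upper half-plane, and $R_-$ is the continuation of $-e^{-2\pi im\tau}F_-$ through the lower half-plane. Put
\[
\varrho=L^{1/3},\qquad c_\pm=F_\pm(\pm\varrho)/D(\varrho).
\]

\begin{lemma}\label{lem_monodromy}
We have
\begin{gather}
c_+c_-=\frac\tau L\Bigl(\frac{2L}{e\tau}\Bigr)^{2L}\bigl(1+O(L^{-1/3})\bigr),\label{product}\\
R_\pm/D=(-1)^\ell c_-e^{\pm2\pi im\tau}\bigl(1+O(\tau L^{-1/3})\bigr)\quad\text{at }x=\varrho,\label{phase}\\
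R_\pm/D=(-1)^\ell c_-e^{O(\tau)},\quad y_\pm=y_D+O(\tau)\quad\text{for }r\in[\tfrac52m,r_2].\label{inward}
\end{gather}
\end{lemma}
\begin{proof}
Use \eqref{Phi} and put $n=\sqrt{L^2+\tau^2|x|^2}$. For $|x|\geq\frac32m$, \eqref{q_diff} gives
\begin{equation}\label{Phi_diff}
\Phi_0=L^2\bigl(1+O(x^{-2})\bigr),\qquad\Phi-\Phi_0=\tau^2x^2+4m\tau^2x+O\bigl(\tau^2+L\tau/|x|\bigr).
\end{equation}
For real $|x|\geq\frac32m$ we have $\Re\Phi\asymp|\Phi|\asymp n^2$, because $\Delta-a^2=x^2-m^2$. For complex $x$ with $\varrho\leq|x|\leq2\varrho$ we have $\Phi=L^2(1+o(1))$. The same statements hold at $\tau=0$.

Consider a path that runs along the negative axis from $-\infty$ to $-2\varrho$, then along a straight segment in the $v$-plane to a point $\varrho e^{i\phi}$ with $\phi\in[0,\pi]$. If $\phi=0$, it may continue along the real axis down to $x=\frac32m$. Such a path is progressive for $-\sqrt\Phi$ and $-\sqrt{\Phi_0}$, with $\Re(p\,dv)\geq cL|dv|$. As in \eqref{threshold}, $\mathcal V=O(1/L)$. The same is true of the mirror image of the path and of the positive half-line.

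\smallskip\noindent\emph{Proof of \eqref{product}.}
Apply Lemma \ref{lem_wkb} to $F_+$, $F_-$ and $D$ on the real half-lines, and fix the constants by the asymptotics at infinity. The factors $|x|^{\mp2m\tau}$ cancel in the product $F_+(x)F_-(-x)$, and $\Phi/\Phi_0=1+O(1/L)$ at $\pm\varrho$. We obtain $c_+c_-=\frac\tau Le^{\mathcal I}(1+O(1/L))$, where
\[
\mathcal I=\lim_{x'\to\infty}\Bigl[\int_\varrho^{x'}\Bigl(\sqrt{\Phi(x)}+\sqrt{\Phi(-x)}-2\sqrt{\Phi_0(x)}\Bigr)\frac{dx}x-2\tau x'+2L\log x'\Bigr].
\]
Expand the first two roots around $\Phi_0+\tau^2x^2$. The terms $\pm4m\tau^2x$ cancel to first order, and $n\geq\max(L,\tau x)$. Hence the expression in parentheses equals $2(n-L)+O(\tau/x)$. An antiderivative of $(n-L)/x$ is $n-L\log(L+n)$. Therefore
\[
\mathcal I=2L\log\frac{2L}{e\tau}+O\Bigl(\frac{\tau^2\varrho^2}L+\frac\tau\varrho\Bigr),
\]
which proves \eqref{product}.

\smallskip\noindent\emph{Proof of \eqref{phase} and \eqref{inward}.}
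Here the WKB error $O(1/L)$ is not enough, since we need an error that vanishes with $\tau$. We compare $F=F_-$ with $D$ directly, using
\[
W(D,F)=DF\,(y_F-y_D),\qquad\partial_xW(D,F)=\frac{q-q_0}\Delta\,DF.
\]
Integrate the second identity along one of the above paths, from $-\infty$ to $x$. By Lemma \ref{lem_wkb}, $|DF|$ at an earlier point of the path is at most $Ce^{-cLl}|DF|(x)$, where $l$ is the arclength between the two points in the $v$-plane. By \eqref{q_diff}, $|q-q_0|/|\Delta|\leq C(\tau^2|x|^2+\tau L/|x|)$. It follows that
\[
|y_F-y_D|\leq C\bigl(\tau^2|x|^3/L+\tau\bigr)
\]
on both half-circles $|x|=\varrho$ and on $[\frac32m,\varrho]$.

Now $\partial_x\log(F/D)=(y_F-y_D)/\Delta$. Along either half-circle from $-\varrho$ to $\varrho$, the function $\log(F/D)$ thus changes by $O(\tau^2\varrho^2/L+\tau/\varrho)=O(\tau L^{-1/3})$. Together with the parity of $D$, this gives \eqref{phase}. Along $[\frac32m,\varrho]$ it changes by $O(\tau)$, which gives \eqref{inward}.
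\end{proof}

\subsection{The horizon solution}
We now show that $R_H$ is close to $Z$. No analysis in the ergoregion is needed beyond Proposition \ref{prop_radial}. Norms of radial functions are taken in $L^2([r_1,r_2])$. For $|\mu|\leq1$, define the smooth function
\[
\psi(\mu)=\lim_{r'\to\infty}\Bigl(\log r'-\int_{r_2}^{r'}\frac{\sqrt{\Delta-a^2\mu^2}}\Delta\,dr\Bigr).
\]

\begin{lemma}\label{lem_inner}
One can normalize $R_H$ so that $R_H(r_2)=Z(r_2)$. Then
\begin{gather*}
\|R_H-Z\|\leq C(\tau+L^{-1})\|Z\|,\qquad\|Z\|^2\asymp L^{-1}e^{2L\psi(k/L)},\\
W(R_\pm,R_H)=(-1)^\ell\,2Lc_-\,e^{O(\tau+1/L)}.
\end{gather*}
\end{lemma}
\begin{proof}
On $[\frac52m,r_2]$ we have $\Re\sqrt q\asymp L$, and $y_+=-\sqrt q+O(1)$ by \eqref{inward}. Let $R_g$ be a solution with $y=\sqrt q$ at $\frac52m$. For the moment, normalize $R_g$ and $R_+$ to equal $1$ there, and write $R_H=\alpha R_g+\beta R_+$. Proposition \ref{prop_radial} applies with $h^{-1}\asymp L$. Taking $r=r'=\frac52m$ in \eqref{kernel} gives $|\beta|\leq CL^N|\alpha|$. On $[3m,r_2]$, the term $\beta R_+$ is therefore exponentially smaller than $\alpha R_g$, and
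\[
R_H=\mathrm{const}\cdot q^{-1/4}e^{\int\sqrt q\,ds}\bigl(1+O(1/L)\bigr),\qquad y_H=\sqrt q+O(1).
\]
Taking $r'=3m$ in \eqref{kernel} then shows that on $[r_1,3m]$,
\[
|R_H|\leq CL^{N+1}|R_H(3m)|\leq e^{-cL}|R_H(r_2)|.
\]
The same argument applies to $Z$, with $D$ in place of $R_+$. By \eqref{q_diff}, $\sqrt q-\sqrt{q_0}=O(\tau)$ on $[3m,r_2]$. This proves the bound on $R_H-Z$, and also $\|Z\|^2\asymp L^{-1}|Z(r_2)|^2$.

At $r_2$ we have $DZ(y_Z-y_D)=2L$ and $|y_Z-y_D|\asymp L$. Hence $|Z(r_2)|\asymp1/|D(r_2)|$, and the WKB formula for $D$ gives $|Z(r_2)|\asymp e^{L\psi(k/L)}$. Finally, $y_H-y_\pm=y_Z-y_D+O(1)$ at $r_2$. Inserting this and \eqref{inward} in $W(R_\pm,R_H)=R_\pm R_H(y_H-y_\pm)$ proves the last claim.
\end{proof}

\subsection{The jump formula}

\begin{proof}[Proof of \eqref{jump}]
Any three solutions satisfy
\[
R_+W(R_-,R_H)+R_-W(R_H,R_+)+R_HW(R_+,R_-)=0.
\]
It follows that
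\[
(G_+-G_-)(r,r')=-\frac{W(R_+,R_-)}{W(R_+,R_H)\,W(R_-,R_H)}\,R_H(r)R_H(r').
\]
The asymptotics \eqref{outgoing} hold on the positive axis for both $R_+$ and $R_-$, so $W(F_+,R_\pm)=2\tau$. Hence $R_+-R_-=\mathsf sF_+$ for a constant $\mathsf s$, and $W(R_+,R_-)=2\tau\mathsf s$. Evaluating at $\varrho$ and using \eqref{phase}, we find
\[
\mathsf s=(-1)^\ell\frac{c_-}{c_+}\Bigl(2i\sin(2\pi m\tau)+O(\tau L^{-1/3})\Bigr).
\]
By \eqref{product} and Stirling's formula,
\[
4L^2c_+c_-=\bigl((2\ell+1)!!\bigr)^2\tau^{-2\ell}\bigl(1+O(L^{-1/3})\bigr).
\]
Combining these identities with Lemma \ref{lem_inner} gives, in operator norm,
\begin{equation}\label{jump_l}
G_+-G_-=\frac{(-1)^{\ell+1}8\pi im\,\tau^{2\ell+2}}{\bigl((2\ell+1)!!\bigr)^2}\Bigl(Z(r)Z(r')+O\bigl(\tau+L^{-1/3}\bigr)\|Z\|^2\Bigr).
\end{equation}

It remains to sum \eqref{blocks}. The function $L\psi(k/L)$ is Lipschitz in $L$, uniformly in $|k|\leq L$. Hence $\|Z_{\ell k}\|\leq C^{\ell-|k|}\|Z_k\|$ for $\ell>|k|$. By \eqref{jump_l}, the block with index $\ell>|k|$ is at most $(C\tau/|k|)^{2(\ell-|k|)}$ times the norm of the leading term in \eqref{jump}. Moreover $\Pi_{|k|}(\tau)=\Pi_{|k|}(0)+O(\tau^2/|k|)$, because the lowest eigenvalue is separated from the others by a gap of size $|k|$. This proves \eqref{jump}.
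\end{proof}

Lemma \ref{lem_inner} also shows that
\begin{equation}\label{Z_norm}
\|\mathcal Z_k\|=\|Z_k\|^2\asymp|k|^{-1}\rho^{2|k|},\qquad\rho=e^{\psi(1)}.
\end{equation}

\section{Ringdown and tail}\label{sec_time}

\subsection{Price's law, uniformly in the azimuthal number}

\begin{proof}[Proof of Thm.\ \ref{thm_price}]
Invert the Laplace transform along $\Im\sigma=\eta_0$. By Proposition \ref{prop_strip} we may move the contour to $\Im\sigma=-\gamma$, wrapping it around the cut. This gives
\[
E(t)f=\frac1{2\pi}\int_{\Im\sigma=-\gamma}e^{-i\sigma t}\Res_k(\sigma)f\,d\sigma+E_{\mathrm{tail}}(t)f,
\]
where
\[
E_{\mathrm{tail}}(t)=\frac1{2\pi i}\int_0^\gamma e^{-\tau t}\bigl(\Res_k(-i\tau+0)-\Res_k(-i\tau-0)\bigr)d\tau.
\]
The first integral is bounded by $Ce^{-\gamma t}\|f\|_{H^d}$. In the second we insert \eqref{jump}. The leading term, integrated over $(0,\infty)$, is $T_k(t)$. An additional factor $\tau$ multiplies this integral by $(2|k|+3)/t$. This bounds the error $O(\tau)$ and also the integral over $\tau>\gamma$, on which $1\leq\tau/\gamma$. The size of $T_k(t)$ follows from \eqref{Z_norm} and Stirling's formula.
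\end{proof}

The same computation, with $e^{-\tau t}\leq1$ for the first entry below, shows that
\begin{equation}\label{upper}
\Env_k(t)\leq Ce^{-\gamma t}+\min\bigl\{(C/|k|)^{2|k|},\ (C/t)^{2|k|+3}\bigr\},\qquad t\geq0.
\end{equation}
In particular, $\int_0^\infty\Env_k(t)\,dt$ is bounded uniformly in $k$.

\subsection{Weakly damped modes and a lower bound}
The next proposition shows that the exponential term in \eqref{upper} is really present. It also completes the proof of Thm.\ \ref{thm_resolvent}.

\begin{prop}\label{prop_lower}
For every $\epsilon>0$ there exist $N,k_0$ such that for $|k|\geq k_0$, the resolvent $\Res_k$ has a pole in $\Im\sigma>-\frac12\numin-\epsilon$, and
\[
\Env_k(t)\geq|k|^{-N}e^{-(\numin/2+\epsilon)t}\qquad\text{for all }t\geq0.
\]
\end{prop}
\begin{proof}
By continuity, choose $\xi\neq0$ in the interior of $\Xi$ with $\nu(\xi)<\numin+\epsilon$. By conjugation we may assume that $\omega:=k/\xi>0$. We again argue along subsequences. The letter $N$ denotes various exponents that do not depend on the subsequence or on $t$. Write
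\[
\sigma=\omega+z,\qquad\lambda=\omega^2\lambda_*(\xi)+\omega\mu,
\]
with $z,\mu\in\C$ bounded.

\smallskip\noindent\emph{Step 1: an angular eigenvalue.}
With $\cos\theta=\tanh\vartheta$, the equation $\A(\sigma)(Se^{ik\varphi})=\lambda Se^{ik\varphi}$ becomes
\[
S_{\vartheta\vartheta}=(-\omega^2V+\mathsf g)S,\qquad\mathsf g=\omega\sin^2\theta\,\bigl(2az(a\sin^2\theta-\xi)-\mu\bigr)+a^2z^2\sin^4\theta.
\]
Here $V$ is positive at $\vartheta=0$, has one simple zero $\vartheta_0>0$, and tends to $-\xi^2$. Let $S\sim c_\omega e^{-|k|\vartheta}$ be the solution recessive at $+\infty$. It is entire in $(z,\mu)$. We choose $c_\omega$ independent of $(z,\mu)$, so that for $z=\mu=0$ the WKB amplitude at $\vartheta=0$ is one.

We use \cite[Ch.\ 11, Thm.\ 3.1]{Olv74}, which allows complex $\mathsf g$. It states that $S$ and $S_\vartheta$ are given by the Airy approximation for the potential $-\omega^2V$, with an error, relative to the envelope of the Airy function, of size at most
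\[
C\Bigl(\exp\Bigl(C\omega^{-1}\Bigl(1+\int|\mathsf g||V|^{-1/2}d\vartheta\Bigr)\Bigr)-1\Bigr).
\]
This is $O(1)$. Hence $S(0)$ and $\omega^{-1}S_\vartheta(0)$ are locally bounded in $(z,\mu)\in\C^2$, and $\sup_{\vartheta\geq0}|S|=O(\omega^{1/6})$.

For real $(z,\mu)$ we may instead absorb $\mathsf g$ into the leading potential, and the error becomes $O(1/\omega)$. The phase integral over the classically allowed region is then its value at $z=\mu=0$ plus
\[
-\frac1{2\omega}\int_0^{\vartheta_0}\frac{\mathsf g\,d\vartheta}{\sqrt V}+o(1)=\Theta(\mu-\beta z)+o(1),\qquad\beta=2a\bigl(a\brac{\sin^2\theta}-\xi\bigr),
\]
with a constant $\Theta>0$. Here we used that $\sin^2\theta\,d\vartheta/\sqrt V$ is the element of the geodesic parameter. The integral over the forbidden region contributes a factor $e^{l(z,\mu)}$, with $l$ linear. Thus, along a subsequence and for some real $\mu_0$,
\[
\bigl(S(0),\ \omega^{-1}S_\vartheta(0)\bigr)\to\pm e^{l(z,\mu)}\Bigl(\cos\Theta(\mu-\mu_0-\beta z),\ \sqrt Q\sin\Theta(\mu-\mu_0-\beta z)\Bigr).
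\]
By Vitali's theorem, the convergence extends from $\R^2$ to compact subsets of $\C^2$.

By Hurwitz's theorem, on any given disc in $z$ the function $S_\vartheta(0)$ has a holomorphic zero $\mu(z)\to\mu_0+\beta z$. The even extension of $S$ then gives an eigenfunction $S_\sigma$ of $\A(\sigma)$, with eigenvalue $\lambda(\sigma)$, that is holomorphic in $\sigma$. As $|S(0)|$ is bounded below, we have $\omega^{-N}\leq\|S_\sigma\|_{L^2}\leq\omega^N$. By ellipticity, $\|S_\sigma\|_{H^d}\leq\omega^N$.

\smallskip\noindent\emph{Step 2: a pole.}
For $\lambda=\lambda(\sigma)$, \eqref{energy} and \eqref{nu} give
\[
\E\to\frac{2\brac{\dot t}z-\mu_0}{\varkappa}=\frac{2(z-z_0)}{\nu(\xi)},\qquad z_0\in\R.
\]
Fix a large radius $\mathsf R$ and consider the half-disc
\[
\mathbb D=\{|z-z_0-i|\leq\mathsf R,\ \Im z\leq1\}.
\]
We apply \S\ref{sec_top} with a correspondingly large $\eta_0$. By Hurwitz's theorem, the zeros of $W(R_\infty,R_H)$ near $\mathbb D$ are finitely many simple zeros
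\[
\sigma_j=\omega+z_0-i(j+\tfrac12)\nu(\xi)+o(1).
\]
Let $\mathsf q(\sigma)$ be the product of the factors $\sigma-\sigma_j$.

Choose a real $\phi_0\in C_c^\infty(\R)$ with $\int\phi_0e^{iw^2/2}dw\neq0$, and put $\phi(r)=\phi_0(w)$, with $w$ as in \eqref{weber}. Define $f_\sigma=\phi S_\sigma\in\mathcal D_k$ and
\[
F(\sigma)=\brac{G(\sigma,\lambda(\sigma))\phi,\phi}\,\brac{S_\sigma,S_{\sigma_0}}.
\]
By \eqref{weber}, $\mathsf qF$ is holomorphic on $\mathbb D$, and
\[
|\mathsf qF|\leq\omega^N\ \text{ on }\mathbb D,\qquad|(\mathsf qF)(\sigma_0)|\geq\omega^{-N}.
\]
By Proposition \ref{prop_strip}, $F(\sigma)=\brac{\Res_k(\sigma)f_\sigma,f_{\sigma_0}}$ for $\Im\sigma>0$. So $\sigma_0$ is a pole of the continuation of $\Res_k$.

\smallskip\noindent\emph{Step 3: the time domain.}
Fix $t\geq0$ and consider the holomorphic function
\[
H(\sigma)=\mathsf q(\sigma)e^{-i\sigma t}\Bigl(F(\sigma)-\int_0^te^{i\sigma t'}\brac{E(t')f_\sigma,f_{\sigma_0}}\,dt'\Bigr)
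\]
on $\mathbb D$. For $\Im\sigma\leq0$, all exponentials that occur after multiplying out have modulus at most one. Since $\Env_k$ is uniformly integrable, $|H|\leq\omega^N$ there. For $\Im\sigma>0$ we have
\[
H(\sigma)=\mathsf q(\sigma)\int_t^\infty e^{i\sigma(t'-t)}\brac{E(t')f_\sigma,f_{\sigma_0}}\,dt'.
\]
So $|H|\leq\omega^N$ on all of $\mathbb D$, and $|H|\leq\omega^N\Env_k(t)$ on the diameter $\Im\sigma=1$. On the other hand, $|H(\sigma_0)|\geq\omega^{-N}e^{t\Im\sigma_0}$.

Let $\varpi$ be the harmonic measure of the diameter at $\sigma_0$. The two-constants theorem gives
\[
\omega^{-N}e^{t\Im\sigma_0}\leq\omega^N\Env_k(t)^\varpi.
\]
Since $\varpi=1-O(1/\mathsf R)$ and $\Im\sigma_0\to-\nu(\xi)/2$, the claim follows by taking $\mathsf R$ large.
\end{proof}

\subsection{The transition time}

\begin{proof}[Proof of Thm.\ \ref{thm_duration}]
Denote the minimum in the theorem by $\Psi$. Let $\epsilon>0$ be small, and take $\gamma=\frac12\numin(1-\epsilon/4)$. It suffices to prove the theorem with a fixed multiple of $\epsilon$ in place of $\epsilon$.

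For $t\leq|k|$, the second term in \eqref{upper} is at most $e^{-\gamma t}$. For $t\geq|k|$, it is at most $t^{-(1-\epsilon/2)(2|k|+3)}$. Hence $-\log\Env_k(t)\geq(1-\epsilon)\Psi$ for large $|k|$ and $t\geq C\log|k|$.

For the opposite inequality, suppose first that $\frac12\numin t\leq(1+\epsilon)(2|k|+3)\log t$. Then Proposition \ref{prop_lower} gives
\[
-\log\Env_k(t)\leq N\log|k|+(\tfrac12\numin+\epsilon)t\leq(1+O(\epsilon))\Psi,
\]
provided that $t\geq C\log|k|$ with $C$ large.

In the remaining case we have $t\geq c|k|\log|k|$ and $e^{-\gamma t}\leq t^{-(1+\epsilon/2)(2|k|+3)}$. Let $\chi$ be a cutoff supported in $(3m,r_2)$ that equals $1$ at distance at least $k^{-2}$ from the endpoints, and put $f=\chi\overline{Z_k}Y_k$. By the proof of Lemma \ref{lem_inner},
\[
\|T_k(t)f\|_{L^2}\geq\tfrac12\|T_k(t)\|\,\|f\|_{L^2},\qquad\|f\|_{H^d}\leq|k|^N\|f\|_{L^2}.
\]
Both error terms in Thm.\ \ref{thm_price} are then $o(1)\|T_k(t)\|\,\|f\|_{L^2}$. Therefore
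\[
\Env_k(t)\geq\tfrac14|k|^{-N}\|T_k(t)\|\geq t^{-(1+\epsilon)(2|k|+3)}.
\]
Since $\Psi=(2|k|+3)\log t$ in this case, the proof is complete.
\end{proof}

\end{document}
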